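\documentclass[peerreview,a4paper]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Avg}{Avg}

\title{Neither classical bound for the Gale--Berlekamp game is tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The value $G_n$ of the Gale--Berlekamp switching game is the smallest $\ell_\infty\to\ell_1$ norm of an $n\times n$ sign matrix. Bounds from the early 1970s place $G_n/n^{3/2}$ asymptotically between $\sqrt{2/\pi}=0.797\ldots$, given by a random strategy, and $1$, given by Hadamard matrices. We prove that neither bound is tight: $0.833\le G_n/n^{3/2}\le 0.99$ for all large $n$. Both proofs rest on the duality between the correlation attainable by a sign and the distortion in one-bit quantization of a linear combination. For the lower bound, we show that the quantization error of the random strategy produces Gaussian fluctuations, which a second move can exploit. For the upper bound, we construct random Hadamard matrices in which this distortion keeps sign vectors away from the subspaces where perfect correlation is possible. As applications, we improve Best's bound on the excess of Hadamard matrices, and show that the Banach--Mazur distance between the cube and the cross-polytope is at most $0.99\sqrt n$ for large $n$.
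\end{abstract}

\section{Introduction}
Let $A\in\{\pm1\}^{n\times n}$ describe an array of lights, and suppose that a player may flip any rows and columns in order to turn on as many lights as possible. The largest imbalance the player can reach, and its value for the worst initial array, are
\begin{align}
\val(A)\triangleq\max_{x,y\in\{\pm1\}^n}y^TAx,\qquad G_n\triangleq\min_{A\in\{\pm1\}^{n\times n}}\val(A).
\end{align}
This is the Gale--Berlekamp switching game, also known as the problem of unbalancing lights~\cite[Section 2.5]{AS}. Two short arguments give the order of $G_n$. If $x$ is uniform and $y=\mathrm{sign}(Ax)$, then each row contributes $(\sqrt{2/\pi}+o(1))\sqrt n$ on average. If $A$ is a Hadamard matrix, then its operator norm is $\sqrt n$, so $\val(A)\le n^{3/2}$. Hence
\begin{align}
\sqrt{2/\pi}-o(1)\le G_n/n^{3/2}\le 1+o(1).\label{eq:classical}
\end{align}
These arguments go back to Brown and Spencer~\cite{BS} and to Gordon and Witsenhausen~\cite{GW}. Pellegrino and Raposo~\cite{PR} give a recent treatment of the upper bound, with multilinear extensions. As far as we know, neither constant has been improved, and it has been open whether either one is correct.

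The upper bound is a plausible candidate. The Sylvester matrix of order $2^k$ attains it for even $k$, and by a theorem of Schmidt~\cite{Schmidt} it does so asymptotically for odd $k$. A Haar orthogonal matrix scaled by $\sqrt n$ has a smaller value, at most $(\sqrt{15}/4+o(1))n^{3/2}$, by a union bound over the $4^n$ pairs $(x,y)$. Its entries, however, are not signs. The contrast between Fourier-type and random orthogonal matrices is familiar from spin glasses~\cite{MPR}.

The same constants appear elsewhere. For a Hadamard matrix $H$, the quantity $\val(H)$ is the largest \textit{excess} (sum of entries) in its equivalence class, for which Best~\cite{Best} proved bounds of the form~\eqref{eq:classical}. Hadamard matrices also give the classical bound $\sqrt n$ on the Banach--Mazur distance between $\ell_1^n$ and $\ell_\infty^n$~\cite{GKM}. Finally, $(n^2-G_n)/2$ is the covering radius of the code generated by the row and column flips~\cite{FS}.

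Our main result rules out both constants in~\eqref{eq:classical}.
\begin{theorem}\label{thm:main}
For all sufficiently large $n$, it holds that $0.833\,n^{3/2}\le G_n\le 0.99\,n^{3/2}$.
\end{theorem}
We do not determine the true constant, nor do we prove that $G_n/n^{3/2}$ converges.

The starting point is an idea of Drach, Berg, Ordentlich and Shayevitz~\cite{DBOS}. To show that quantized functions fall short of the spectral bound on correlation, they split an inner product between a dominant subspace and its complement. They then bound the projection onto that subspace through the distortion in quantizing a linear combination of independent variables. The upper bound in~\eqref{eq:classical} is also a spectral bound, but a Hadamard matrix has no dominant singular subspace. We construct one in which a family of low-dimensional subspaces takes this role, while the matrix acts like a block-wise random rotation on their complements. The same duality drives the lower bound. Quantizing $Ax$ sends a fraction $1-2/\pi$ of the energy to higher Fourier degrees, and we recover part of it.

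Several other ingredients are borrowed. The matrices are randomized versions of the weaving construction~\cite{Craigen,Dita}. Adding continuous noise in order to use differential entropy follows~\cite{DBOS}, and deducing Gaussianity from a $45^\circ$ rotation is the device used by Geng and Nair~\cite{GN}. For orthogonal matrices, the Gaussian limit in our lower bound is of the kind known from the universality of message passing~\cite{DLS}. Here we need it for arbitrary sign matrices.

Section~\ref{sec:prelim} collects the known results that we use, and Section~\ref{sec:quant} proves the quantization estimate. The two halves of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}. Section~\ref{sec:apps} contains the applications, and the numerical inequalities are verified in the appendices.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations and definitions}
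Logarithms are natural. We write $h$ for differential entropy, $h_b$ for the binary entropy function, and $W_2$ for the quadratic Wasserstein distance. The letter $Z$ denotes a standard Gaussian variable, with density $\varphi$ and distribution function $\Phi$.

For $u,v\in\R^m$ we use the \textit{normalized} inner product $\langle u,v\rangle=\frac1m\sum_iu_iv_i$ and its norm $\|u\|$, so that sign vectors have norm $1$. The vector $u\one_S$ is obtained from $u$ by zeroing the entries outside $S$. The unnormalized Euclidean norm of a tensor $f$ is $|f|$. For a symmetric tensor, $f\otimes_rf$ is the contraction of two copies of $f$ along $r$ indices.

The maximum defining $\val(A)$ may be taken over $x,y\in[-1,1]^n$. Consequently, passing to a submatrix cannot increase $\val$.

\subsection{Random signed permutations}
The \textit{profile} $\nu(u)$ of $u\in\R^m$ is the law of $\pm u_i$, with a uniform index and an independent uniform sign. Let $P$ be a uniform signed permutation, and let $\xi$ have $m$ i.i.d.\ entries with law $\nu(u)$. Then $Pu$ is distributed as $\xi$ conditioned on $\nu(\xi)=\nu(u)$. If the entries of $u$ have at most $r$ distinct absolute values, the method of types~\cite[Chapter 11]{CT} therefore gives, for every set $\mathcal E$,
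\begin{align}
\Pr(Pu\in\mathcal E)\le(m+1)^r\Pr(\xi\in\mathcal E).\label{eq:types}
\end{align}

\subsection{Spectral decomposition of majority}
Define $\omega_q$ by $\frac2\pi\arcsin\rho=\sum_q\omega_q\rho^q$. Thus $\omega_1=2/\pi$, $\omega_q=0$ for even $q$, and $\sum_q\omega_q=1$. For odd $n$, the degree-$q$ part of $\mathrm{sign}(x_1+\cdots+x_n)$ on $\{\pm1\}^n$ is
\begin{align}
\kappa_{q,n}\,n^{-q/2}\sum_{l_1,\ldots,l_q\text{ distinct}}x_{l_1}\cdots x_{l_q},\label{eq:maj}
\end{align}
where $q!\,\kappa_{q,n}^2\to\omega_q$ as $n\to\infty$~\cite[Section 5.3]{OD}. We will also use the following central limit theorem. For Gaussian inputs it is due to Nualart and Peccati~\cite{NP} and Peccati and Tudor~\cite{PT}. It transfers to signs by the invariance principle~\cite{MOO}; see~\cite{NPR}.

\begin{lemma}\label{lem:clt}
Fix $Q$. For $1\le q\le Q$, let $f_q=f_q^{(n)}$ be symmetric $q$-tensors over $\R^n$ that vanish whenever two indices coincide. Assume that $\max_l|f_1(l)|\to0$, that $|f_q\otimes_rf_q|\to0$ for $1\le r<q$, and that $\sum_qq!\,|f_q|^2\to s$. Then, for uniform $x\in\{\pm1\}^n$,
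$$\sum_{q\le Q}\ \sum_{l_1,\ldots,l_q}f_q(l_1,\ldots,l_q)\,x_{l_1}\cdots x_{l_q}$$
converges in law to $\mathcal N(0,s)$.
\end{lemma}

\section{One-bit quantization of linear combinations}\label{sec:quant}
\subsection{Duality}
Let $D(W)$ be the least mean squared error in quantizing a random variable $W$ to two levels $\pm\kappa$. The largest correlation of $W$ with a sign is $\E|W|$, and optimizing over $\kappa$ gives
\begin{align}
(\E|W|)^2+D(W)=\E W^2.\label{eq:duality}
\end{align}
This is the symmetric two-level form of the projection-quantization duality of~\cite{DBOS}. We need to count the sign vectors that are well correlated with a given vector, so we replace $|W|$ by its soft version $\log(2\cosh W)$. Define
$$\Gamma(\lambda)\triangleq\E\log(2\cosh\lambda Z),\qquad\lambda\ge0.$$
This function is increasing and $1$-Lipschitz, with $\Gamma(0)=\log2$. Since $\log(2\cosh x)=|x|+\log(1+e^{-2|x|})$ and the density of $|Z|$ is at most $\sqrt{2/\pi}$,
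\begin{align}
\Gamma(\lambda)\le\sqrt{\frac2\pi}\left(\lambda+\frac{\pi^2}{24\lambda}\right).\label{eq:Gamma}
\end{align}

\subsection{A dimension-free bound}
\begin{lemma}[Gaussian domination]\label{lem:dom}
Let $b\ge4$, and let $W$ be a sum of $b$ independent symmetric random variables, each of variance at most $\Lambda^2/b$. If $\sigma^2=\E W^2$, then
$$\E\log(2\cosh W)\le\Gamma(\sigma)+\frac{\Lambda^4}{4b}.$$
\end{lemma}
\begin{proof}
Let $v_j$ be the variances and put $r_j=v_jt^2/2$. The $j$-th characteristic function at $t$ is at least $1-r_j$. If $\Lambda^2t^2\le2b$, then every $r_j\le1$, and
$$\E\cos tW\ge\prod_j(1-r_j)\ge\prod_je^{-r_j}-\frac12\sum_jr_j^2\ge e^{-\sigma^2t^2/2}-\frac{\Lambda^4t^4}{8b}.$$
For larger $t$ the right-hand side is at most $-1$, so the resulting bound holds for all $t$. Now apply the identities
$$\log\cosh x=\int_0^\infty\frac{1-\cos tx}{t\sinh(\pi t/2)}\,dt,\qquad\int_0^\infty\frac{t^3\,dt}{\sinh(\pi t/2)}=2$$
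to $W$ and to $\sigma Z$.
\end{proof}
\begin{remark}
Rescaling $W$ and using~\eqref{eq:duality} gives $D(W)\ge(1-2/\pi)\sigma^2-o(1)$ as $b\to\infty$. The summands may be heavy-tailed, so $W$ need not be close to Gaussian.
\end{remark}

\section{A lower bound: the spectral approach}\label{sec:lower}
The player draws $x$ uniformly, sets $y=\mathrm{sign}(Ax)$, and then replaces $x$ by the best response to $y$. Let $M=A/\sqrt n$ have rows $m_1,\ldots,m_n$, and define
$$f_{j,q}\triangleq\sum_iM_{ij}\,m_i^{\otimes q},\qquad\psi(s)\triangleq\E\big|\sqrt{2/\pi}+\sqrt s\,Z\big|.$$
The function $\psi$ is increasing, and $\psi(0)$ is the classical lower bound.

\begin{lemma}[Second move]\label{lem:second}
Fix $C$ and $Q$, and let $s_j=\sum_{q=3}^Q\omega_q|f_{j,q}|^2$. Uniformly over sign matrices of odd order $n\to\infty$ with $\|M\|_{\rm op}\le C$,
$$\frac{\val(A)}{n^{3/2}}\ge\frac1n\sum_j\psi(s_j)-C\Big(\sum_{q>Q}\omega_q\Big)^{1/2}-o(1).$$
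\end{lemma}
\begin{proof}
We have $\val(A)\ge\sqrt n\sum_j\E|(M^Ty)_j|$. Let $z$ be the part of $M^Ty$ of degree at most $Q$ in $x$. Each $y_i$ is a majority of signed coordinates of $x$, so
$$\E\|M^Ty-z\|^2\le C^2\sum_{q>Q}\omega_q+o(1).$$
It thus suffices to prove $\E|z_j|\ge\psi(s_j)-o(1)$, uniformly in $j$. By~\eqref{eq:maj}, the degree-$q$ part of $z_j$ has kernel $\kappa_{q,n}f_{j,q}$, restricted to distinct indices.

Let $K_r$ be the entrywise $r$-th power of $MM^T$, and let $\Delta=\mathrm{diag}(M_{1j},\ldots,M_{nj})$. Since $MM^T$ is positive semidefinite with unit diagonal, the Schur product theorem gives $\|K_r\|_{\rm op}\le C^2$ for $r\ge1$. The columns of $M$ are unit vectors and $\|\Delta\|_{\rm op}^2=1/n$. Hence
\begin{align}
|f_{j,q}|^2\le C^2,\qquad|f_{j,q}\otimes_rf_{j,q}|^2=\mathrm{tr}\big[(\Delta K_r\Delta K_{q-r})^2\big]\le C^8/n\quad(1\le r<q).\label{eq:contr}
\end{align}
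The set $L=\{l:|f_{j,1}(l)|>n^{-1/8}\}$ has size $O(n^{1/4})$, and it contains $j$ because $f_{j,1}(j)=1$.

Fix $q\ge3$. The entries of $f_{j,q}$ with a given first index have total squared mass $O(n^{-1/2})$, since this mass is a diagonal entry of $f_{j,q}\otimes_{q-1}f_{j,q}$. Also $f_{j,q}(l,l,\cdot)=f_{j,q-2}/n$, so the entries with a repeated index have total squared mass $O(1/n)$. Zeroing all entries with a repeated index or an index in $L$ therefore changes $f_{j,q}$, and its contractions, by $o(1)$ in norm.

Up to an error that is $o(1)$ in mean square, we obtain
$$z_j=\kappa_{1,n}\sum_{l\in L}f_{j,1}(l)x_l+\zeta,$$
where $\zeta$ depends only on the coordinates outside $L$. Its variance is bounded and is at least $s_j-o(1)$. Averaging over the coordinates in $L\setminus\{j\}$ gives $\E|z_j|\ge\E|\kappa_{1,n}x_j+\zeta|-o(1)$.

Along any sequence of matrices and indices for which the variance of $\zeta$ converges, Lemma~\ref{lem:clt} and~\eqref{eq:contr} show that $\zeta$ is asymptotically Gaussian. First absolute moments converge because second moments are bounded. The uniform claim follows by passing to subsequences.
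\end{proof}

The variances $s_j$ can depend on $j$. The next lemma prevents them from being concentrated on a few columns.
\begin{lemma}\label{lem:spread}
If $J\subseteq[n]$ has size $\alpha n$ and $q$ is odd, then $\sum_{j\in J}|f_{j,q}|^2\ge\alpha^{q+1}n$.
\end{lemma}
\begin{proof}
Keeping only the entries with all indices in $J$, the sum is at least
$$\sum_{l_0,\ldots,l_q\in J}\Big(\sum_iM_{il_0}\cdots M_{il_q}\Big)^2=\sum_{i,i'}\Big(\sum_{l\in J}M_{il}M_{i'l}\Big)^{q+1}.$$
All terms on the right are nonnegative, and each term with $i=i'$ equals $\alpha^{q+1}$.
\end{proof}

The following numerical facts are verified in Appendix~\ref{app:lower}.
\begin{lemma}\label{lem:num1}
For $s\ge0$ we have $\psi(s)\ge0.8332+\psi'(0.3)(\min\{s,3\}-0.3)$. For $\alpha\in[0,1]$ we have $\sum_{q\ge3}\omega_q\alpha^{q+1}+3(1-\alpha)\ge0.303$. Moreover, $\psi(1-2/\pi)>0.85$.
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
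We may assume $\val(A)\le n^{3/2}$. The factorization form of Grothendieck's inequality~\cite{Pisier} provides probability vectors $p,p'$ such that, for all real $x,y$,
$$|y^TAx|\le2\val(A)\Big(\sum_ip_iy_i^2\Big)^{1/2}\Big(\sum_jp'_jx_j^2\Big)^{1/2}.$$
Fix a small $\eps>0$, and delete the rows and columns whose weight exceeds $1/(\eps n)$. What remains contains a square submatrix $A'$ of odd order $n'\ge(1-\eps)n-2$, with $\|A'\|_{\rm op}\le2\sqrt n/\eps$.

Apply Lemma~\ref{lem:second} to $A'$ with $C=3/\eps$, and let $J=\{j:s_j\le3\}$ have size $\alpha n'$. For large $Q$, Lemmas~\ref{lem:spread} and~\ref{lem:num1} give
$$\frac1{n'}\sum_j\min\{s_j,3\}\ge\sum_{q=3}^Q\omega_q\alpha^{q+1}+3(1-\alpha)\ge0.3.$$
Hence the average of $\psi(s_j)$ is at least $0.8332$. Letting $n\to\infty$, then $Q\to\infty$, and then $\eps\to0$ yields $\liminf G_n/n^{3/2}\ge0.8332$.
\end{proof}

\section{An upper bound: the rate distortion approach}\label{sec:upper}
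This section proves the following statement.
\begin{theorem}\label{thm:had}
There is an integer $K$ such that, for every sufficiently large order $N$ of a Hadamard matrix, there is a Hadamard matrix $H$ of order $n=KN$ with $\val(H)\le0.9895\,n^{3/2}$.
\end{theorem}
Paley's construction gives a Hadamard matrix of order $p+1$ for every prime $p\equiv3\pmod4$, and the ratio of consecutive such primes tends to $1$. Taking submatrices, Theorem~\ref{thm:had} thus implies the upper bound in Theorem~\ref{thm:main}.

\subsection{Construction}
Let $b\ge4$ be a power of two, let $\ell\ge2$, and put $n=b2^\ell N$. A vector \textit{at level} $t$ is an element $u\in\R^n$ divided into $b2^t$ blocks $u_j$ of equal length. We write $\Avg_j$ for the average over blocks, so that $\|u\|^2=\Avg_j\|u_j\|^2$. Fix Hadamard matrices $H_b$ and $H_N$, and define the following orthogonal maps.
\begin{itemize}
\item $T$ divides its input into $n/b$ groups of size $b$ and multiplies each by $H_b/\sqrt b$. Output $j$ of group $i$ is placed in position $i$ of block $j$ at level $0$.
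\item $P_t$ applies a uniform signed permutation to each block at level $t$. All these permutations are independent.
\item $B_t$ replaces each block $(z_i)$ at level $t$ by the two blocks $\big((z_{2i-1}\pm z_{2i})/\sqrt2\big)_i$ at level $t+1$.
\item $F$ multiplies each block at level $\ell$ by $H_N/\sqrt N$.
\end{itemize}
Set $O=FB_{\ell-1}P_{\ell-1}\cdots B_0P_0T$. By induction, the image of a standard basis vector at level $t$ has exactly one nonzero entry in each block, equal to $\pm(b2^t)^{-1/2}$. Therefore $H=\sqrt n\,O$ is a Hadamard matrix, and $\val(H)/n^{3/2}=\max_{x,y}\langle y,Ox\rangle$.

For $1\le t<\ell$, write $O=V_tP_tU_t$, where $U_t=B_{t-1}P_{t-1}\cdots B_0P_0T$. The three factors are independent. The map $V_t$ sends each block at level $t$ orthogonally onto its own set of output coordinates. In particular, every block of $V_t^Ty$ has norm $1$ when $y$ is a sign vector.

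We fix $\eps=10^{-4}$ and $\Lambda=4/\eps$. We will then choose $b$, a sparsity parameter $\delta$, and $\ell$, in this order. The phrase ``with high probability'' refers to $N\to\infty$.

\subsection{Sparse subspaces}
\begin{definition}[Rates]
Let $\mathcal W_t$ be the set of vectors at level $t$ with at most $\delta n$ nonzero entries and with all block norms at most $\Lambda$. For sign vectors $x,y$, define
\begin{align*}
R_t(x)&\triangleq\min_{w\in\mathcal W_t}\big[\Gamma(\|w\|)-\langle U_tx,w\rangle\big],\\
R'_t(y)&\triangleq\min_{w\in\mathcal W_t}\big[\Avg_j\log(2\cosh\|w_j\|)-\langle V_t^Ty,w\rangle\big].
\end{align*}
\end{definition}
Taking $w=0$ shows that both rates are at most $\log2$. They behave like description lengths, in the following sense.

\begin{lemma}[Kraft inequalities]\label{lem:kraft}
There exist $b$ and $\delta\in(0,1/2)$, with $h_b(\delta)\le\eps$, such that for every $\ell$ and $1\le t<\ell$, with high probability,
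\begin{align}
\sum_xe^{-nR_t(x)}\le e^{\eps n},\qquad\sum_ye^{-nR'_t(y)}\le e^{\eps n}.\label{eq:kraft}
\end{align}
\end{lemma}
\begin{proof}
Put $\eta=\eps/10$, and choose $b$ with $\Lambda^4/(4b)\le\eta$. The set $\mathcal W_t$ contains an $\eta$-net $\mathcal M$ of size at most $e^{nh_b(\delta)}(3\Lambda/\eta)^{\delta n}$. Both bracketed expressions above are $2$-Lipschitz in $w$. Bounding the maximum over the net by a sum, and then summing over $x$, gives
\begin{align}
\sum_xe^{-nR_t(x)}\le e^{2\eta n}\sum_{w\in\mathcal M}\exp\Big(\sum_i\log\big(2\cosh(U_t^Tw)_i\big)-n\Gamma(\|w\|)\Big).\label{eq:net}
\end{align}
In the analogous bound for $y$, every exponent is nonpositive, by the concavity of $r\mapsto\log\cosh\sqrt r$ applied within each block. So the second sum in~\eqref{eq:kraft} is at most $e^{2\eta n}|\mathcal M|$.

Fix $w\in\mathcal M$ and condition on $P_1,\ldots,P_{t-1}$. Then $U_t^Tw=T^TP_0^Tz$, where $z$ is a fixed vector at level $0$ with $\|z\|=\|w\|$ and with block norms at most $\Lambda$. Form $z^\circ$ by zeroing the entries of absolute value above $\sqrt b\Lambda^2/\eta$, and rounding the others toward zero to multiples of $\eta$.

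The zeroed entries affect at most a fraction $\eta^2/\Lambda^2$ of the coordinates of $T^TP_0^Tz$. By Cauchy--Schwarz, each of the two operations changes this vector by at most $\eta n$ in $\ell_1$. Together they change the sum over $i$ in~\eqref{eq:net} by at most $2\eta n$.

By~\eqref{eq:types}, at the cost of a factor polynomial in $n$, we may replace each block of $P_0^Tz^\circ$ by i.i.d.\ samples from its profile. The $n/b$ output groups of $T^T$ are then independent and bounded. Each output coordinate satisfies the hypothesis of Lemma~\ref{lem:dom}, with $\sigma=\|z^\circ\|\le\|w\|$. Hoeffding's inequality now gives
$$\Pr\Big(\frac1n\sum_i\log\big(2\cosh(U_t^Tw)_i\big)>\Gamma(\|w\|)+4\eta\Big)\le n^{O(1)}e^{-\kappa n},$$
where $\kappa>0$ depends only on $b$ and $\eps$. Choose $\delta$ so small that the bound on $|\mathcal M|$ is at most $e^{n\min\{\eta,\kappa/2\}}$. This choice does not depend on $\ell$, and a union bound over $\mathcal M$ finishes the proof.
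\end{proof}

\subsection{Gaussian profiles}
\begin{definition}[Regular vector]
A sign vector $x$ is \textit{regular at level} $t$ if there is a set $S$ of at most $\delta n$ coordinates such that every block of $u'=(U_tx)\one_{S^c}$ satisfies
$$W_2\big(\nu(u'_j),\mathcal N(0,\|u'_j\|^2)\big)\le\eps.$$
For each such $x$ we fix one choice of $S$, depending only on $U_tx$.
\end{definition}

\begin{lemma}\label{lem:regular}
There exists $\ell$ such that, with high probability, every sign vector is regular at some level $1\le t<\ell$.
\end{lemma}
\begin{proof}
Fix $x$ and put $U_0=T$. Consider a block $z$ of $P_tU_tx$, of length $m$ and with profile $\nu$. Let $\hat\pi$ be the empirical law of the pairs $(z_{2i-1},z_{2i})$. Let $(X_1,X_2)$ have the law obtained by symmetrizing $\hat\pi$ under exchange and under simultaneous negation. Both marginals are $\nu$, and the laws of $(X_1\pm X_2)/\sqrt2$ are the profiles of the two blocks produced from $z$ by $B_t$.

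The entries of $z$ lie in a finite set that does not depend on $N$. By convexity, $D_{\rm KL}(\hat\pi\|\nu\otimes\nu)\ge I(X_1;X_2)$. Given $U_t$, inequality~\eqref{eq:types} and the method of types show that any particular $\hat\pi$ has probability at most $n^{O(1)}e^{-mI(X_1;X_2)/2}$. There are polynomially many choices of types for all blocks and levels together. Hence
\begin{align}
\sum_{t=0}^{\ell-1}\Avg_jI(X_1;X_2)\le2\label{eq:cost}
\end{align}
fails with probability at most $n^{O(1)}e^{-n}$. With high probability it therefore holds for all $2^n$ vectors $x$.

Add independent standard Gaussian noise, setting $Y_i=X_i+Z_i$ and $Y_\pm=(Y_1\pm Y_2)/\sqrt2$. Joint entropy is invariant under rotation, so
$$I(Y_+;Y_-)=I(Y_1;Y_2)+h(Y_+)+h(Y_-)-2h(Y_1).$$
After averaging over blocks, the entropy terms telescope in $t$. At every level, the average of $h(Y_1)-h(Z)$ lies in $[0,\frac12\log2]$, since the average second moment of the profiles is $1$. Also $I(Y_1;Y_2)\le I(X_1;X_2)$.

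Call $I(X_1;X_2)+I(Y_+;Y_-)$ the \textit{defect} of the block. By~\eqref{eq:cost}, the average defects sum to at most $4+\log2$. So some level $1\le t<\ell$ has average defect at most $5/(\ell-1)$.

Let $L=4/\delta$. Choose $\tau$ such that $L/\tau^2\le\delta/2$, and such that zeroing the values outside $[-\tau,\tau]$ moves each $\mathcal N(0,s)$ with $s\le L$ by at most $\eps/4$ in $W_2$. We claim that there is $\gamma>0$, depending only on $\delta$ and $\eps$, with the following property. If $\E X_1^2\le L$ and the defect is at most $\gamma$, then the law of $X_1\one\{|X_1|\le\tau\}$ is within $\eps/2$ of a centered Gaussian in $W_2$.

If not, take counterexamples whose defects tend to zero. By tightness, a subsequence of the laws of $(X_1,X_2)$ converges weakly. Mutual information is lower semicontinuous, so in the limit $Y_1,Y_2$ are independent and so are $Y_+,Y_-$. The Kac--Bernstein theorem states that independent variables with independent sum and difference are Gaussian. Thus $Y_1$ is Gaussian, and dividing characteristic functions gives $X_1\sim\mathcal N(0,s)$ with $0\le s\le L$. The truncated laws converge weakly and have bounded support, so they converge in $W_2$. This is a contradiction.

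Choose $\ell$ with $5/(\gamma(\ell-1))\le\delta/4$. At the level found above, let $S$ contain all blocks of $U_tx$ with squared norm above $L$ or defect above $\gamma$, and all remaining entries of absolute value above $\tau$. Markov's inequality gives $|S|\le(\delta/4+\delta/4+\delta/2)n$. Each block of $u'$ has a profile within $\eps/2$ of some $\mathcal N(0,s)$. Then $|\sqrt s-\|u'_j\||\le\eps/2$, which proves regularity.
\end{proof}

\subsection{Correlation on the complement}
\begin{lemma}\label{lem:dense}
With high probability, the following holds for every $1\le t<\ell$, every $x$ that is regular at level $t$, every sign vector $y$, and every set $S'$ of at most $\delta n$ coordinates. Writing $v'=(V_t^Ty)\one_{(S')^c}$, there are numbers $\rho_j\in[0,1)$ such that
\begin{align}
\langle P_tu',v'\rangle&\le\|u'\|\big(\Avg_j\rho_j^2\|v'_j\|^2\big)^{1/2}+2\eps,\label{eq:dense1}\\
\Avg_j\tfrac12\log\frac1{1-\rho_j^2}&\le R_t(x)+R'_t(y)+4\eps.\label{eq:dense2}
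\end{align}
\end{lemma}
\begin{proof}
Fix $t$ and condition on $U_t,V_t$ satisfying~\eqref{eq:kraft}. Then $P_t$ is still uniform. Fix $x,y,S'$, and let $r$ be the right-hand side of~\eqref{eq:dense2}. Each rate is at least $-\eps$ by~\eqref{eq:kraft}, so $0<r<2$. Let there be $k=b2^t$ blocks of length $m$.

Draw independent $\theta_j$ uniformly from the sphere $\{\theta\in\R^m:\|\theta\|=1\}$. Let $\theta_j^*$ be the signed rearrangement of $\theta_j$ with the same signs, and the same ordering of absolute values, as $u'_j$. Ties and zeros are resolved in a fixed way. The signed permutation taking $\theta_j^*$ to $\theta_j$ is uniform and independent of $\theta_j^*$, so we may take it to be the $j$-th block of $P_t$.

Put $g_j=\|u'_j\|\theta_j$. Monotone rearrangement attains $W_2$, so regularity gives
$$\|P_tu'-g\|\le\eps+\max_jW_2\big(\nu(\theta_j),\mathcal N(0,1)\big).$$
The last term is independent of $P_t$ and tends to zero in probability. Thus for large $N$, conditionally on $P_t$, we have $\|P_tu'-g\|\le2\eps$ with probability at least $1/2$. On this event, Cauchy--Schwarz gives~\eqref{eq:dense1} with $\rho_j=|\langle\theta_j,v'_j\rangle|/\|v'_j\|$, where $\rho_j=0$ if $v'_j=0$.

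These $\rho_j$ are independent. Each nondegenerate one has density at most $\sqrt m\,(1-\rho^2)^{(m-3)/2}$ on $[0,1]$, so $\E(1-\rho_j^2)^{-(m-3)/2}\le\sqrt m$. By Markov's inequality, they violate~\eqref{eq:dense2} with probability at most $m^{k/2}e^{-(n-3k)r}$.

The event that no choice of $(\rho_j)$ satisfies both inequalities depends only on $P_t$. Its probability is therefore at most twice this bound, which is $n^{O(1)}e^{-nr}$. Summing over $x$ and $y$ by~\eqref{eq:kraft}, and over the at most $e^{\eps n}$ sets $S'$, gives $n^{O(1)}e^{-\eps n}$.
\end{proof}

\subsection{Combining the two subspaces}
Define
$$s(a)\triangleq\min\{\log2,\ 1.127-a,\ 1.76-2a,\ 3.274-4a\}.$$
The following inequalities are verified in Appendix~\ref{app:upper}.
\begin{lemma}\label{lem:num2}
For $r\in[0,1]$, $\rho\in[0,1)$ and $a\in[0,0.82]$,
\begin{align}
&r\rho^2\le0.87r+0.0014+0.1\Big(\tfrac12\log\frac1{1-\rho^2}-\sqrt r\log2\Big),\label{eq:num2a}\\
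&0.87+0.13a^2+1.101\big(0.0014+0.1s(a)\big)\le0.9781.\label{eq:num2b}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:had}]
Take $K=b2^\ell$, and fix permutations for which the conclusions of Lemmas~\ref{lem:kraft},~\ref{lem:regular} and~\ref{lem:dense} hold. Let $x,y$ be sign vectors, and let $x$ be regular at level $t$, with exceptional set $S$. Write $u=U_tx$ and $v=V_t^Ty$. Let $S'$ be the image of $S$ under $P_t$, and put $w=P_t^T(v\one_{S'})$. The vector $w$ is supported on $S$, and
\begin{align}
\langle y,Ox\rangle=\langle u,w\rangle+\langle P_tu',v'\rangle.\label{eq:split}
\end{align}
Let $c_j=\|w_j\|\le1$ and $c=\|w\|$, so that $\|v'_j\|^2=1-c_j^2$. If $c\ge\eps$ and $\langle u,w\rangle>0$, set $a=\langle u,w\rangle/c$. Otherwise set $a=0$. In both cases,
\begin{align}
\langle u,w\rangle\le ac+\eps,\qquad\|u'\|^2\le1-a^2.\label{eq:a}
\end{align}

We first bound the rate of $x$. If $a>0$, then $\lambda w/c\in\mathcal W_t$ for $0\le\lambda\le4$, so $R_t(x)\le\Gamma(\lambda)-\lambda a$. Taking $\lambda=0,1,2,4$ and using~\eqref{eq:Gamma} gives $R_t(x)\le s(a)$. This also holds when $a=0$. Since $R_t(x)\ge-\eps$, we get $s(a)\ge-\eps$, and hence $a\le0.82$.

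Next we bound the rate of $y$, using test vectors obtained by rescaling the blocks of $v\one_{S'}$. The infimum of $\log(2\cosh\lambda)-\lambda c_j$ over $\lambda\ge0$ is $h_b(\frac{1-c_j}2)$. This expression equals $\lambda(1-c_j)+\log(1+e^{-2\lambda})$, so restricting to $\lambda\le\Lambda$ costs at most $e^{-2\Lambda}\le\eps$. The standard bound $h_b(p)\le2\sqrt{p(1-p)}\log2$ then gives
$$R'_t(y)\le\Avg_j\sqrt{1-c_j^2}\,\log2+\eps.$$

Apply~\eqref{eq:num2a} with $r=1-c_j^2$, average over $j$, and use~\eqref{eq:dense2}. This gives
$$\Avg_j\rho_j^2\|v'_j\|^2\le0.87(1-c^2)+E,\qquad E\triangleq0.0014+0.1\big(s(a)+5\eps\big)>0.$$
Combining~\eqref{eq:dense1},~\eqref{eq:split} and~\eqref{eq:a}, and applying Cauchy--Schwarz,
\begin{align*}
\langle y,Ox\rangle-3\eps&\le ac+\sqrt{1-a^2}\sqrt{0.87(1-c^2)+E}\\
&\le\Big(\frac{a^2}{0.87}+1-a^2\Big)^{1/2}(0.87+E)^{1/2}\\
&\le\big(0.87+0.13a^2+1.101E\big)^{1/2},
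\end{align*}
where the last step uses $a\le0.82$. By~\eqref{eq:num2b}, we conclude that $\langle y,Ox\rangle\le\sqrt{0.9781+\eps}+3\eps<0.9895$.
\end{proof}

\section{Applications}\label{sec:apps}
\subsection{Improved bounds on the excess of Hadamard matrices}
\begin{corollary}
The rows and columns of every Hadamard matrix of sufficiently large order $n$ can be signed so that its entries sum to at least $0.85\,n^{3/2}$. This statement is false with $0.99$ in place of $0.85$.
\end{corollary}
\begin{proof}
Delete one row and one column. The remaining matrix has odd order, and the off-diagonal entries of its $MM^T$ are $\pm1/(n-1)$. Hence $|f_{j,q}|^2=1+o(1)$ for $q\ge3$, uniformly in $j$. Lemma~\ref{lem:second}, with $C=2$ and $Q\to\infty$, gives the asymptotic lower bound $\psi(1-2/\pi)>0.85$. The second claim follows from Theorem~\ref{thm:had}.
\end{proof}

\subsection{The distance between the cube and the cross-polytope}
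Let $d_n=\min_B\|B\|_{1\to\infty}\|B^{-1}\|_{\infty\to1}$, the minimum being over invertible $n\times n$ matrices. This is the Banach--Mazur distance between $\ell_1^n$ and $\ell_\infty^n$.
\begin{corollary}
For all sufficiently large $n$, it holds that $d_n\le0.99\sqrt n$.
\end{corollary}
\begin{proof}
A Hadamard matrix $H$ of order $m$ has $\|H\|_{1\to\infty}=1$ and $H^{-1}=H^T/m$, so $d_m\le\val(H)/m$. Block-diagonal matrices show that $d_{m+k}\le d_m+d_k$. Expanding $k$ in binary and using Sylvester matrices then gives $d_k=O(\sqrt k)$. Finally, write $n=m+k$, where $m$ is an order covered by Theorem~\ref{thm:had} and $k=o(n)$.
\end{proof}

\appendices
\section{Proof of Lemma~\ref{lem:num1}}\label{app:lower}
With $t=\sqrt{2/(\pi s)}$, direct integration gives
$$\psi(s)=\sqrt{2/\pi}+2\sqrt s\,\big(\varphi(t)-t\Phi(-t)\big),\qquad\psi'(s)=\varphi(t)/\sqrt s.$$
Thus $\psi$ is convex on $[0,2/\pi]$ and concave afterwards. The formulas give
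$$\psi(0.3)\approx0.83329,\quad\psi'(0.3)\approx0.2521,\quad\psi(3)\approx1.526,\quad\psi(1-2/\pi)\approx0.85008.$$
The tangent at $0.3$ lies below $\psi$ on $[0,2/\pi]$. Its value at $3$ is less than $1.515$, so by concavity it also lies below $\psi$ on $[2/\pi,3]$. Monotonicity of $\psi$ handles $s>3$.

The second expression in the lemma equals $\frac2\pi(\alpha\arcsin\alpha-\alpha^2)+3(1-\alpha)$, which is convex in $\alpha$. At $\alpha=0.9826$ its value exceeds $0.3032$ and its derivative lies in $(-0.003,0)$. The tangent at this point exceeds $0.303$ throughout $[0,1]$.

\section{Proof of Lemma~\ref{lem:num2}}\label{app:upper}
With $d=1-\rho^2$, inequality~\eqref{eq:num2a} reads
$$rd-0.05\log d-0.13r-0.1\sqrt r\log2\ge-0.0014.$$
For $r\le0.05$, the minimum over $d\in(0,1]$ is at $d=1$, and
$$0.87r-0.1\sqrt r\log2\ge-\frac{(0.1\log2)^2}{3.48}>-0.0014.$$
For $r\ge0.05$, the minimum is at $d=0.05/r$ and equals
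$$0.05\big(1+\log(20r)\big)-0.13r-0.1\sqrt r\log2.$$
This is concave in $\log r$. It exceeds $0.02$ at $r=0.05$ and exceeds $0.0004$ at $r=1$, so it is positive in between.

The left-hand side of~\eqref{eq:num2b} is convex on each interval where $s$ is affine. It therefore suffices to check the points $a=0$, $1.127-\log2$, $0.633$, $0.757$ and $0.82$. The values there are at most $0.948$, $0.973$, $0.9781$, $0.974$ and $0.959$, respectively.

\end{document}
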